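\documentclass[12pt,centertags,oneside]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ddc}{dd^c}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\PSH}{\mathrm{PSH}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\avg}{\mathrm{avg}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}

\title{\bf Solving complex Monge-Amp\`ere equations by random interpolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the hypersurface of degree $k$ through the largest possible number of independent random points with a non-pluripolar law $\mu$ converges almost surely, after normalization, to the solution of the Monge-Amp\`ere equation with right-hand side $\mu$. The pluricomplex energy of every probability measure is shown to be a limit of integrals of logarithms of Vandermonde determinants. Our method also proves that Berman's point processes on a Fano manifold converge to the K\"ahler-Einstein volume form when the latter exists and is unique.
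\end{abstract}

\noindent\textbf{\textit{Keywords:}} Monge-Amp\`ere equation, pluricomplex energy, random interpolation, large deviations.

\noindent\textbf{\textit{Mathematics Subject Classification 2020:}} 32W20, 32U15, 32Q20, 60F10.

\section{Introduction}

Let $X$ be a complex projective manifold of dimension $n$ and $L$ a big line bundle on $X$, endowed with a smooth Hermitian metric $|\cdot|$ of curvature form $\theta$. For a $\theta$-psh function $\psi$, let $\MA(\psi):=\vol(L)^{-1}\langle(\ddc\psi+\theta)^n\rangle$ be the normalized non-pluripolar product. This paper is about recovering the solution of
\begin{align}\label{eq-MA}
\MA(\varphi)=\mu,\qquad \sup_X\varphi=0,
\end{align}
directly from the probability measure $\mu$. After the work of Yau \cite{Yau} and Ko{\l}odziej \cite{Kol}, it was shown in \cite{BEGZ,Dinew,GZ07} that (\ref{eq-MA}) has a unique solution whenever $\mu$ is non-pluripolar, that is, has no mass on pluripolar sets.

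In dimension one, $\varphi$ is the logarithmic potential of $\mu$ and the energy of $\mu$ is a double integral. No such formulas are known in higher dimension, and the range of the Monge-Amp\`ere operator has been described instead by testing $\mu$ against whole classes of quasi-psh functions. For the finite energy classes $\mathcal E_\chi$, this was done by Do Duc Thai and Vu \cite{TV}, following \cite{Cegrell,GZ07}, and later by Darvas, Di Nezza and Lu \cite{DDL}. For H\"older continuous solutions, see \cite{DN}. Our goal is to find the missing formulas.

We need some notation. Let $R_k:=H^0(X,L^k)$ and $N=N_k:=\dim R_k$. Fix a smooth probability volume form $dV$, equal to $\MA(0)$ if $\theta$ is K\"ahler. For an orthonormal basis $(s_i)$ of $R_k$ in $L^2(dV)$, put
$$\Delta_k(x_1,\ldots,x_N):=\det\big(s_i(x_j)\big),\qquad W_k:=-\frac1{kN}\log|\Delta_k|^2 .$$
There is exactly one divisor in $|L^k|$ through $N-1$ general points $x=(x_1,\ldots,x_{N-1})$, namely that of $\Delta_k(x,\cdot)$. Our main result says that this divisor solves (\ref{eq-MA}) in the limit.

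\begin{theorem}\label{th-main}
Let $\mu$ be a non-pluripolar probability measure, and let $x_1,x_2,\ldots$ be independent random points with law $\mu$. Then the following holds almost surely. Whenever divisors $D_k\in|L^k|$ pass through $x_1,\ldots,x_{m_k}$ and $m_k/N_k\to t$, every limit point $T$ of the currents $k^{-1}[D_k]$ satisfies
$$\langle T^n\rangle\ge t\,\vol(L)\,\mu .$$
If $t=1$, for instance if $D_k$ is the unique divisor through $x_1,\ldots,x_{N_k-1}$, then
$$k^{-1}[D_k]\longrightarrow\ddc\varphi+\theta,$$
where $\varphi$ is the solution of (\ref{eq-MA}).
\end{theorem}

For example, the Ricci-flat metric of a polarized Calabi-Yau manifold is obtained by sampling the canonical volume form and solving one linear system for each $k$. In the equidistribution theorems for Gaussian sections \cite{SZ} and Fekete points \cite{BBWN}, the limit is prescribed by a metric on $L$. Here no metric enters the construction of $D_k$.

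The role of the Green kernel is played by the function
$$G_k(x,y):=\frac1k\log\frac{|\Delta_k(x,y)|^2}{\sup_X|\Delta_k(x,\cdot)|^2},\qquad x\in X^{N-1},\ y\in X .$$

\begin{corollary}\label{cor-range}
Let $\mu$ and $\varphi$ be as above. Then
\begin{align}\label{eq-Green}
\varphi=\lim_{k\to\infty}\int_{X^{N-1}}G_k(x,\cdot)\,d\mu^{\otimes(N-1)}(x)\quad\text{in }L^1(X).
\end{align}
Assume that $\theta$ is K\"ahler. For every continuous increasing function $\chi$ with $\chi(0)=0$, the $\chi$-energy of $\varphi$ is given by
$$\int_X-\chi(\varphi)\,d\mu=\lim_{M\to\infty}\lim_{k\to\infty}\int_{X^N}-\chi\big(\max\{G_k,-M\}\big)\,d\mu^{\otimes N},$$
and $\varphi$ is bounded if and only if $\mu^{\otimes N}(G_k<-M)\to0$ for some constant $M$.
\end{corollary}

For $L$ ample and $\mu$ a smooth volume form, (\ref{eq-Green}) is, up to normalization, the formula for the solution of the Calabi-Yau equation conjectured by Berman \cite[Section 6]{Ber17}. The last assertion concerns the problem of describing the measures with bounded potentials; see \cite[Problem 1.4]{DN} and \cite[Section 2.3]{DGZ}.

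We turn to the energy. Let $P(u)$ be the largest $\theta$-psh function below $u$. Let $I$ be the Monge-Amp\`ere energy, that is, the primitive of $\MA$ with $I(P(0))=0$, and let $\mathcal E^1:=\{I>-\infty\}$. Put
$$E^*(\mu):=\sup_{\psi\in\mathcal E^1}\Big(I(\psi)-\int_X\psi\,d\mu\Big),\qquad E_k(\mu):=\int_{X^N}W_k\,d\mu^{\otimes N}.$$
When $\theta$ is K\"ahler, $E^*(\mu)$ is the \emph{pluricomplex energy} of $\mu$. It is finite exactly when $\mu\in\MA(\mathcal E^1)$ \cite{BBGZ}.

\begin{theorem}\label{th-energy}
Assume that $\theta$ is K\"ahler. For every probability measure $\mu$ on $X$,
$$\lim_{k\to\infty}E_k(\mu)=E^*(\mu)\in[0,\infty].$$
In particular, (\ref{eq-MA}) has a solution in $\mathcal E^1$ if and only if $\liminf_kE_k(\mu)<\infty$.
\end{theorem}

Thus finite energy is detected by the integrability of one explicit sequence of functions. It was known that $E^*$ is the $\Gamma$-limit of $W_k$ \cite{Ber14}; see also \cite{BL}. This describes the best configurations close to $\mu$ and yields $\liminf E_k\ge E^*$. For independent points, the existence of the limit was an open problem even for volume forms; see \cite[Problem 4.10 and Section 6]{Ber17}.

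Let us comment on the proofs. The asymptotics of $W_k$ are easy to compute for a suitable determinantal point process. We pass to independent points by replacing one point at a time, as in Lindeberg's proof of the central limit theorem. This works because, in each variable separately, $k^{-1}\log|\Delta_k|^2$ stays in a compact family of $\theta$-psh functions up to an additive constant. Theorem \ref{th-main} follows by applying the result to the solution of an obstacle problem. For Theorem \ref{th-energy} we need two more facts: $E_k$ is convex, and $E_k\le C(1+E^*)$ uniformly in $k$.

A quantitative form of the replacement argument applies to the point processes at negative temperature introduced in \cite{Ber18}. Let $\theta$ be K\"ahler, $\mu_0$ a smooth probability volume form, and $\Ent$ the entropy relative to $\mu_0$. Put $F_\gamma:=\Ent-\gamma E^*$, with $F_\gamma:=\infty$ where $\Ent=\infty$. Let $\delta(L)$ be the supremum of those $\gamma$ for which $F_\gamma$ is bounded below. By \cite{Zhang} and Legendre duality, this is the stability threshold of \cite{FO}. For a finite sequence of points $x$, we denote by $\delta_x$ its empirical probability measure.

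\begin{theorem}\label{th-Fano}
Let $0<\gamma<\delta(L)$ and $Z_k:=\int_{X^N}|\Delta_k|^{-2\gamma/k}d\mu_0^{\otimes N}$. Then
$$\lim_{k\to\infty}-N^{-1}\log Z_k=\inf F_\gamma .$$
Under $Z_k^{-1}|\Delta_k|^{-2\gamma/k}\mu_0^{\otimes N}$, the measures $\delta_x$ satisfy a large deviation principle with speed $N$ and rate function $F_\gamma-\inf F_\gamma$.

In particular, let $X$ be a Fano manifold with a unique K\"ahler-Einstein metric. Take $L=K_X^{-1}$, $\gamma=1$, and let $\mu_0$ be the normalized volume form defined by the metric of $L$. Then $\delta_x$ converges in probability to the normalized K\"ahler-Einstein volume form.
\end{theorem}

This convergence was conjectured in \cite[Section 6]{Ber18}; see also \cite[Conjecture 1.2]{Ber21}. The statement includes the finiteness of $Z_k$ for large $k$, but, as stressed in \cite{Ber21}, the convergence is a separate analytic problem. It was known at positive temperature ($\gamma<0$) \cite{Ber17} and on log Fano curves \cite{Ber21}. We do not treat Fano manifolds with holomorphic vector fields, for which see the conjectures in \cite{ABS}, nor transcendental cohomology classes.

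Theorems \ref{th-main}, \ref{th-energy} and \ref{th-Fano} are proved in Sections \ref{sec-main}, \ref{sec-energy} and \ref{sec-Fano} respectively.

\section{Proof of Theorem \ref{th-main}}\label{sec-main}

The letters $c,C$ denote positive constants independent of $k$, which may change from line to line. The integer $k$ is always large, and $N_k\sim\vol(L)k^n/n!$. Let $\PSH_0$ be the set of $\theta$-psh functions with supremum $0$. For $s\in R_k\setminus\{0\}$, put
$$\psi_s:=k^{-1}\log\big(|s|^2/\sup\nolimits_X|s|^2\big)\in\PSH_0 .$$
We normalize $\ddc$ so that $\ddc\psi_s+\theta=k^{-1}[s=0]$.

For a continuous function $u$, let $H_u(s):=\int_X|s|^2e^{-ku}dV$. Determinants and eigenvalues of Hermitian forms are taken relative to $H_0$ unless stated otherwise. The Bergman function of a positive definite form $H$ is $B_H:=\sup_{s\ne0}|s|^2/H(s)$. It equals $\sum|s_i|^2$ for any $H$-orthonormal basis. We will use the following known facts.

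\medskip\noindent
(F1) (\cite{GZbook}) The set $\PSH_0$ is compact in $L^1(X)$, and there is $\alpha>0$ such that $\int_Xe^{-\alpha\psi}dV\le C$ on $\PSH_0$. For $u$ continuous, the map $\psi\mapsto\sup_X(\psi-u)$ is continuous on $\theta$-psh functions (Hartogs' lemma).

\medskip\noindent
(F2) (\cite[Sections 2 and 4]{BBGZ}) The functional $I$ is nondecreasing and upper semi-continuous, and $I(\psi+a)=I(\psi)+a$ for constants $a$. Let $v\in\mathcal E^1$ and $\nu:=\MA(v)$. Then $\nu$ is a probability measure, and for $f$ continuous the derivative of $\epsilon\mapsto I(P(v+\epsilon f))$ at $0$ is $\int f\,d\nu$. If $P(0)\in L^1(\nu)$, then $E^*(\nu)=I(v)-\int v\,d\nu$.

\medskip\noindent
(F3) (\cite{BB}) For $u$ continuous, $H_u(s)\le\sup_X|s|^2e^{-ku}\le e^{o(k)}H_u(s)$ uniformly in $s\in R_k$, and $-(kN)^{-1}\log\det H_u\to I(P(u))$.

\medskip
Hadamard's inequality gives $|\Delta_k(x)|^2\le\det H_u\prod_jB_{H_u}(x_j)$. Hence, uniformly in $x\in X^N$,
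\begin{align}\label{ine-Hadamard}
W_k(x)\ge I(P(u))-\int_Xu\,d\delta_x-o(1).
\end{align}
Integrating and letting $u$ decrease to an element of $\mathcal E^1$, we obtain
\begin{align}\label{ine-liminf}
\liminf_{k\to\infty}E_k(\mu)\ge E^*(\mu)
\end{align}
for every probability measure $\mu$.

We call a finite non-pluripolar measure $\sigma$ \emph{tame} if
$$\lim_{M\to\infty}\ \sup_{\psi\in\PSH_0}\int_X(-\psi-M)_+\,d\sigma=0 .$$
By (F1), measures with bounded density are tame.

\begin{lemma}\label{le-tame}
$(i)$ If $\sigma$ is tame, then the map $\PSH_0\to L^1(\sigma)$ is continuous, hence has compact image.

$(ii)$ If $\mu$ is a non-pluripolar probability measure, then there are increasing Borel sets $Y_l$ such that $\mu(Y_l)\to1$ and each $\mathbf 1_{Y_l}\mu$ is tame.
\end{lemma}

\begin{proof}
Fix a K\"ahler form $\omega\ge\theta$, and write $\omega_v:=\ddc v+\omega$. If uniformly bounded $\omega$-psh functions converge in $L^1(X)$, then their integrals against any finite non-pluripolar measure converge. This is a standard consequence of Mazur's lemma and the pluripolarity of negligible sets; see \cite[Lemma 5.2]{Cegrell}. Given $\psi_j\to\psi$ in $\PSH_0$, apply it to $\max\{\psi_j,-M\}$ and $\max\{\psi_j,\psi,-M\}$. We find that
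\begin{align}\label{eq-inmeasure}
\max\{\psi_j,-M\}\to\max\{\psi,-M\}\quad\text{in }L^1(\sigma)
\end{align}
for every finite non-pluripolar $\sigma$. This implies $(i)$.

For $(ii)$, write $\mu=a\,\omega_v^n$ with $v$ of full mass and $a=(\int\omega^n)^{-1}$ \cite{GZ07}. Let $v_j$ be smooth $\omega$-psh functions decreasing to $v$. By Egorov's theorem, the convergence is uniform on a set $Y$ with $\mu(Y)$ as close to $1$ as we like. Given $\eta>0$, choose $j$ with $v>v_j-\eta$ on $Y$, and put $w:=\max\{v,v_j-\eta\}$. Then $|w-v_j|\le\eta$, and $\mathbf 1_Y\mu\le a\,\omega_w^n$ by plurifine locality. Let $\psi\in\PSH_0$, $M'>M$ and $g:=\max\{\psi,-M\}-\max\{\psi,-M'\}$. Integration by parts and (F1) give
$$\int_Xg\,\omega_w^n=\int_Xg\,\omega_{v_j}^n+\sum_{i=0}^{n-1}\int_X(w-v_j)\,\ddc g\wedge\omega_w^i\wedge\omega_{v_j}^{n-1-i}\le C_je^{-\alpha M}+2n\eta/a .$$
Letting $M'\to\infty$, then $M\to\infty$, then $\eta\to0$ shows that $\mathbf 1_Y\mu$ is tame. Finite unions of such sets have the same property.
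\end{proof}

For a tame probability measure $\nu$ and a positive definite form $H$ on $R_k$, put
$$J_\nu(H):=-\frac1{kN}\log\det H-\frac1k\int_X\log B_H\,d\nu .$$
The maximizers of $J_\nu$ are the $\nu$-balanced forms of \cite{BLY,Don09}; see also \cite[Section 7]{BBGZ}. We use the determinantal processes attached to them.

\begin{lemma}\label{le-DPP}
The functional $J_\nu$ attains its maximum, and there is a symmetric probability measure $\bP_\nu$ on $X^N$ such that

$(i)$ the conditional law of $x_j$ given $x_1,\ldots,x_{j-1}$ is at most $\frac N{N-j+1}\nu$; in particular, each $x_j$ has law $\nu$, and $\bP_\nu\le e^N\nu^{\otimes N}$;

$(ii)$ $\int W_k\,d\bP_\nu\le\max J_\nu+1/k$.
\end{lemma}

\begin{proof}
The functional is continuous and invariant under scaling. Normalize the least eigenvalue of $H$ to be $1$. If $s$ is a corresponding eigenvector, then $k^{-1}\log B_H\ge\psi_s$. So $J_\nu(H)\to-\infty$ as the largest eigenvalue tends to $\infty$, and a maximizer $H$ exists.

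Let $(s_i)$ be $H$-orthonormal and $e_i:=(N/B_H)^{1/2}s_i$. The vanishing of the differential of $J_\nu$ says that the $e_i$ are orthonormal in $L^2(\nu)$. Put
$$\bP_\nu:=p\,\nu^{\otimes N},\qquad p:=\frac{|\det(e_i(x_j))|^2}{N!}=\frac{N^N}{N!}\,\frac{|\Delta_k(x)|^2}{\det H\prod_jB_H(x_j)}\cdot$$
The law of $(x_1,\ldots,x_j)$ has density $(N-j)!/N!$ times the Gram determinant of the vectors $e(x_1),\ldots,e(x_j)$, where $e:=(e_i)_i$; see \cite{HKPV}. These vectors have squared length $N$, so the quotient of two consecutive Gram determinants is at most $N$. This gives $(i)$. Assertion $(ii)$ follows from $\int\log p\,d\bP_\nu\ge0$ and $N^N/N!\le e^N$.
\end{proof}

Here is the replacement identity. For $x,y\in X^N$, let $\psi_j:=\psi_s$, where $s$ is the section $\Delta_k(x_1,\ldots,x_{j-1},\cdot,y_{j+1},\ldots,y_N)$. Telescoping gives
\begin{align}\label{eq-exchange}
W_k(y)-W_k(x)=\frac1N\sum_{j=1}^N\big(\psi_j(x_j)-\psi_j(y_j)\big),
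\end{align}
provided that none of the intermediate determinants vanishes. This holds $\nu^{\otimes2N}$-almost everywhere if $\nu$ has no mass on hypersurfaces. The point is that $\psi_j$ depends only on $x_1,\ldots,x_{j-1},y_{j+1},\ldots,y_N$.

\begin{proposition}\label{pro-tame}
If $\nu$ is a tame probability measure, then $E_k(\nu)\to E^*(\nu)$.
\end{proposition}

\begin{proof}
Let $x$ and $y$ be independent, with laws $\bP_\nu$ and $\nu^{\otimes N}$. Let $\nu_j$ be the conditional law of $x_j$ given $x_1,\ldots,x_{j-1}$. By (\ref{eq-exchange}),
$$E_k(\nu)-\int W_k\,d\bP_\nu=\frac1N\sum_{j=1}^N\E\int_X\psi_j\,d(\nu_j-\nu).$$
Since $\psi_j\le0$, every summand is at most $\sup_{\PSH_0}\int|\psi|\,d\nu<\infty$.

Fix $\epsilon\in(0,1)$ and consider $j\le(1-\epsilon)N$, so that $\nu_j\le\nu/\epsilon$. By Lemma \ref{le-tame}, there are bounded functions $g_1,\ldots,g_q$ such that each element of $\PSH_0$ is within $\epsilon^2$ of one of them in $L^1(\nu)$. Thus
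$$\Big|\int_X\psi_j\,d(\nu_j-\nu)\Big|\le2\epsilon+\sum_{a=1}^q\Big|\int_Xg_a\,d(\nu_j-\nu)\Big|.$$
By symmetry, $\int g_a\,d\nu_j$ is a conditional expectation of $(N-j+1)^{-1}\sum_{i\ge j}g_a(x_i)$. This average has mean $\int g_a\,d\nu$. Its variance is $O(1/(\epsilon N))$, because the law of $(x_1,x_2)$ is at most $\frac N{N-1}\nu^{\otimes2}$, hence is within $O(1/N)$ of $\nu^{\otimes2}$ in total variation. Letting $k\to\infty$ and then $\epsilon\to0$, we get
$$E_k(\nu)\le\max J_\nu+o(1).$$

Let $H^{(k)}$ be a maximizer, scaled so that $\phi_k:=k^{-1}\log B_{H^{(k)}}\in\PSH_0$. Pass to a subsequence along which $J_\nu(H^{(k)})$ tends to its upper limit and $\phi_k\to\phi$. Let $u>\phi$ be continuous. By (F1), $\phi_k\le u$ for large $k$, and then $H_u\le H^{(k)}$. By (F3) and Lemma \ref{le-tame},
$$\limsup_{k\to\infty}\max J_\nu\le I(P(u))-\int_X\phi\,d\nu .$$
As $u$ decreases to $\phi$, so does $P(u)$, and the right-hand side tends to $I(\phi)-\int\phi\,d\nu\le E^*(\nu)$. We conclude by (\ref{ine-liminf}).
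\end{proof}

We will apply this to the solution of the following obstacle problem.

\begin{lemma}\label{le-obstacle}
Let $\sigma$ be a tame measure of mass less than $1$, and $u$ a smooth function. Then there is $v\in\mathcal E^1$ with $v\le u$ such that $\MA(v)=\sigma+\rho$, where $\rho\ge0$ has bounded density and is carried by $\{v=u\}$.
\end{lemma}

\begin{proof}
The functional $I(\psi)-\int\psi\,d\sigma$ is upper semi-continuous and at most $C+(1-\sigma(X))\sup_X\psi$. So it has a maximizer $v\in\mathcal E^1$ among the $\theta$-psh functions $\psi\le u$. If $f$ is continuous and $v+\epsilon f\le u$ for small $\epsilon>0$, then $I(P(v+\epsilon f))-\epsilon\int f\,d\sigma\le I(v)$. By (F2), this gives $\int f\,d\rho\le0$ for $\rho:=\MA(v)-\sigma$.

We may take any $f\le0$, and also any $f$ with compact support in the open set $\{v<u\}$. Hence $\rho\ge0$, and $\rho$ is carried by $\{v=u\}$. On that set $\langle(\ddc v+\theta)^n\rangle$ coincides with $(\ddc u+\theta)^n$ by \cite{DT}, so $\rho$ has bounded density.
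\end{proof}

Let $w\le u$ be continuous functions. For a finite set $S\subset X$, let $V(S)\subset R_k$ be the space of sections vanishing on $S$. Let $e^{k\lambda_i}$ be the eigenvalues of $H_w$ relative to $H_u$ on $V(S)$, and put
$$f_k(S):=\sum_i\lambda_i .$$
We have $0\le\lambda_i\le\|u-w\|_\infty$. By interlacing, adding a point to $S$ lowers $f_k(S)$ by an amount between $0$ and $\|u-w\|_\infty$. Replacing $w$ by a smaller function can only raise $f_k(S)$.

\begin{lemma}\label{le-norms}
Let $\mu$ and $(x_j)$ be as in Theorem \ref{th-main}. Let $0<\tau<\tau'<1$, and let $Y$ be a Borel set such that $\sigma:=\tau\mathbf 1_Y\mu$ is tame and nonzero. Let $u,v$ be as in Lemma \ref{le-obstacle}, and let $w$ be continuous with $v\le w\le u$. Then almost surely
$$f_k\big(\{x_1,\ldots,x_{\lceil\tau'N\rceil}\}\big)=o(N).$$
\end{lemma}

\begin{proof}
The measure $\nu:=\MA(v)=\sigma+\rho$ is tame. Draw independent points $z_1,\ldots,z_N$ with law $\nu$, recording for each whether it comes from $\sigma$ or from $\rho$. Let $S$ be the set of those coming from $\sigma$. Almost surely $\Delta_k(z)\ne0$, so $\dim V(S)=N-\#S$.

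Take an $H_w$-orthonormal basis of $V(S)$ which is also $H_u$-orthogonal, and complete it to an $H_w$-orthonormal basis of $R_k$. The evaluation matrix at $z$ is block triangular. Hadamard's inequality for the two blocks gives
$$|\Delta_k(z)|^2\le\det H_w\cdot\prod_{z_j\in S}B_{H_w}(z_j)\cdot e^{-kf_k(S)}\prod_{z_j\notin S}B_{H_u}(z_j).$$
At the points $z_j\notin S$ we have $v=w=u$ almost surely. So (F3) yields
$$N^{-1}f_k(S)\le W_k(z)-I(P(w))+\int_Xw\,d\delta_z+o(1).$$
Take expectations. By Proposition \ref{pro-tame}, (F2) and $P(w)\ge v$, we get
$$\limsup_{k\to\infty}N^{-1}\E f_k(S)\le\int_X(w-v)\,d\nu .$$
Applying this to continuous functions below $w$ which decrease to $v$ shows that $\E f_k(S)=o(N)$.

Let $m:=\lceil\tau'N\rceil$. Both $S$ and $\{x_1,\ldots,x_m\}\cap Y$ consist of a binomial number of independent points with law $\mathbf 1_Y\mu/\mu(Y)$. Since $\tau<\tau'$, they can be coupled so that the first set lies in the second with probability tending to $1$. As $0\le f_k\le CN$, it follows that $\E f_k(\{x_1,\ldots,x_m\})=o(N)$. By the bounded differences inequality \cite[Theorem 6.2]{BLM}, the probability that $f_k(\{x_1,\ldots,x_m\})$ exceeds its mean by $\epsilon N$ is at most $e^{-c\epsilon^2N}$. The Borel-Cantelli lemma concludes the proof.
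\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th-main}]
We apply Lemma \ref{le-norms} to countably many data: rational $\tau<\tau'$, the sets $Y_l$ of Lemma \ref{le-tame}, functions $u$ in a countable set $\mathcal U$ of smooth functions which is dense in $\mathcal C^0(X)$, and, for each resulting $v$, a sequence of functions $w$ decreasing to $v$. Fix a sequence $(x_j)$ for which all these conclusions hold and $\Delta_k(x_1,\ldots,x_N)\ne0$ for all large $k$. Then necessarily $t\le1$, and we may assume $t>0$.

Let $s_k$ define $D_k$. Along a subsequence, $\psi_{s_k}\to\psi$ with $T=\ddc\psi+\theta$. Take data as above with $\tau'<t$ and $u>\psi$. We claim that $\psi\le w$. Consider
$$b(\phi):=\sup_X(\phi-w)-\sup_X(\phi-u).$$
This functional is continuous by (F1) and unchanged when a constant is added to $\phi$. If the claim fails, then $b(\psi)>0$.

Let $\epsilon>0$ be small, $l:=\lfloor\epsilon k\rfloor$ and $k':=k+l$. For every nonzero $g\in R_l$, the function $\psi_{s_kg}$ differs by a constant from $(k\psi_{s_k}+l\psi_g)/k'$, which is within $C\epsilon+o(1)$ of $\psi$ in $L^1(X)$. Hence, by (F3), for $\epsilon$ small and $k$ large,
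$$H_w\ge e^{k'b(\psi)/2}H_u\quad\text{on }s_kR_l\subset R_{k'} .$$
We may also assume that $m_k\ge\lceil\tau'N_{k'}\rceil$. The min-max principle now gives
$$f_{k'}\big(\{x_1,\ldots,x_{\lceil\tau'N_{k'}\rceil}\}\big)\ge N_l\,b(\psi)/2\ge cN_{k'},$$
contradicting Lemma \ref{le-norms}. The claim follows, and therefore $\psi\le v$.

Choose $u_i>\psi$ in $\mathcal U$ decreasing to $\psi$. The corresponding $v_i$ satisfy $\psi\le v_i\le P(u_i)$ and $\MA(v_i)\ge\sigma$. As $P(u_i)$ decreases to $\psi$, we have $v_i\to\psi$ in capacity. Locally write $\theta=\ddc h$, and let $U:=\{\psi+h>-M\}$. By plurifine locality,
$$\big(\ddc\max\{v_i+h,-M\}\big)^n\ge\vol(L)\,\mathbf 1_U\sigma .$$
The Monge-Amp\`ere operator is continuous along uniformly bounded sequences converging in capacity \cite{GZbook}. So the same inequality holds with $\psi$ in place of $v_i$. Restricting to $U$ and letting $M\to\infty$ gives $\MA(\psi)\ge\tau\mathbf 1_Y\mu$. Letting $\tau\to t$ and $\mu(Y)\to1$, we get $\MA(\psi)\ge t\mu$.

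If $t=1$, then equality holds because $\MA(\psi)$ has mass at most $1$. By uniqueness, every limit point $\psi$ equals $\varphi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-range}]
By Theorem \ref{th-main}, $G_k(x_1,\ldots,x_{N-1},\cdot)\to\varphi$ in $L^1(X)$ almost surely. These functions lie in $\PSH_0$, so dominated convergence gives (\ref{eq-Green}). By (\ref{eq-inmeasure}), the law of $G_k$ under $\mu^{\otimes N}$ converges weakly to the law of $\varphi$ under $\mu$. This proves the formula for the $\chi$-energy. It also shows that the last condition of the corollary holds if and only if $\mu(\varphi<-M)=0$ for some $M$. In that case the comparison principle gives $\int_{\{\varphi<-M\}}\theta^n=0$, so $\varphi\ge-M$.
\end{proof}

\section{Proof of Theorem \ref{th-energy}}\label{sec-energy}

From now on $\theta$ is K\"ahler. Put $B:=B_{H_0}$ and $\theta_k:=\theta+k^{-1}\ddc\log B$. By the Tian-Catlin-Zelditch expansion \cite{Zel}, $B/N\to1$ in $\mathcal C^2(X)$. In particular, $B\ge1$ and $\theta/2\le\theta_k\le2\theta$ for large $k$. Let $\MA_k$ and $I_k$ be the normalized Monge-Amp\`ere operator and energy for $\theta_k$-psh functions.

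\begin{lemma}\label{le-geodesic}
There are numbers $\epsilon_k\to0$ with the following property. If $(s_i)$ is an $H_0$-orthonormal basis, $\lambda_i\ge0$ and $\phi:=k^{-1}\log\big(B^{-1}\sum e^{-k\lambda_i}|s_i|^2\big)$, then
$$I_k(\phi)\ge-(1+\epsilon_k)N^{-1}\sum\lambda_i .$$
\end{lemma}

\begin{proof}
Let $\phi_t$ be obtained by replacing $\lambda_i$ with $t\lambda_i$. The function $(x,\zeta)\mapsto\phi_{\mathrm{Re}\,\zeta}(x)$ is $\theta_k$-psh on $X\times\mathbb C$, so $I_k(\phi_t)$ is convex in $t$; see \cite{Don05} or \cite[Section 6]{BBGZ}. At $t=0$ it vanishes and has derivative $-\sum\lambda_i\int|s_i|^2B^{-1}\MA_k(0)$. It remains to note that $B^{-1}\MA_k(0)\le(1+\epsilon_k)N^{-1}dV$.
\end{proof}

For a nonzero subspace $V\subset R_k$, let $B_V$ be the Bergman function of $H_0|_V$, and put $\psi_V:=k^{-1}\log(B_V/B)\le0$. The next estimate is of Chern-Levine-Nirenberg type, with a gain given by the relative codimension of $V$.

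\begin{lemma}\label{le-CLN}
Let $V$ have codimension $m$, let $M\ge1$, and let $u$ be $\theta$-psh with $-M\le u\le0$. Then, with $C$ independent of $V,M,u$,
$$\int_X(-\psi_V-2M)_+\,\MA(u)\le C\big(e^{-\alpha M}+Mm/N\big).$$
\end{lemma}

\begin{proof}
Since $u/2$ is $\theta_k$-psh and $\MA(u)\le2^n\MA_k(u/2)$, it suffices to treat $\MA_k(u)$ for $\theta_k$-psh $u$ with $-M\le u\le0$. In this proof, $\omega_v:=\ddc v+\theta_k$. Let $M'>2M$, $\psi:=\max\{\psi_V,-M'\}$ and $g:=\max\{\psi,-2M\}-\psi$. Integration by parts and plurifine locality give
$$\int_Xg\,(\omega_u^n-\theta_k^n)=\sum_{j=0}^{n-1}\int_Xu\,\ddc g\wedge\omega_u^j\wedge\theta_k^{n-1-j}\le M\sum_{j=0}^{n-1}\int_{\{\psi\le-2M\}}\omega_\psi\wedge\omega_u^j\wedge\theta_k^{n-1-j}.$$
Put $v:=(\psi+u-2M)/3$. The measures on the right are at most $3^n\omega_v^n$, and
$$\{\psi\le-2M\}\subset\{\psi<v\}\subset\{\psi\le-M\}.$$
Moreover $\int g\,\theta_k^n\le Ce^{-\alpha M}$ by (F1), since $\psi_V\ge\psi_s-1$ for nonzero $s\in V$. So the comparison principle yields
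\begin{align}\label{ine-CLN}
\int_Xg\,\omega_u^n\le Ce^{-\alpha M}+CM\int_{\{\psi\le-M\}}\omega_\psi^n .
\end{align}

Let $\psi':=\max\{\psi_V,-M\}$. The measures $\omega_\psi^n$ and $\omega_{\psi'}^n$ have the same mass and agree on $\{\psi>-M\}$. Hence
$$M\int_{\{\psi\le-M\}}\omega_\psi^n\le\int_X-\psi'\,\omega_{\psi'}^n\le C|I_k(\psi'/2)| .$$
Put $b:=B_V/B\in[0,1]$ and $a:=e^{-kM}\le1/4$. Then $(b+a(1-b))^2\le\max\{a,b\}$. Indeed, this holds at $b=a$ and $b=1$, and the left-hand side is increasing and convex in $b$. So $\psi'/2\ge\phi$, where $\phi$ is the function of Lemma \ref{le-geodesic} with $\lambda_i=0$ on $V$ and $\lambda_i=M$ on $V^\perp$. Thus $|I_k(\psi'/2)|\le2Mm/N$. Insert this in (\ref{ine-CLN}) and let $M'\to\infty$.
\end{proof}

\begin{proposition}\label{pro-uniform}
There are $C$ and $k_0$ such that $E_k(\mu)\le C(1+E^*(\mu))$ for all $k\ge k_0$ and all probability measures $\mu$.
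\end{proposition}

\begin{proof}
We may assume that $\mu=\MA(v)$ with $v\in\mathcal E^1$ and $\sup_Xv=-1$. For integers $a\ge0$, put
$$M_a:=2^{a+1},\qquad A_a:=\{-M_a<v\le-2^a\},\qquad q_a:=\mu(v\le-2^a).$$
Then $\mathbf 1_{A_a}\mu\le\MA(\max\{v,-M_a\})$. We say that the points of $A_a$ have depth $a$.

Let $x$ have law $\mu^{\otimes N}$. Order its points by decreasing depth, breaking ties by the index. Let $V_j$ be the space of sections vanishing at the points which precede $x_j$. Gram-Schmidt orthogonalization gives $|\Delta_k(x)|^2=\prod_jB_{V_j}(x_j)$, so
$$W_k(x)\le-N^{-1}\sum_j\psi_{V_j}(x_j).$$
If $x_j$ has depth $a$, then $V_j$ is a space $V_{j,a}\ne0$ determined by $j$, $a$ and the other points. The expected codimension of $V_{j,a}$ is at most $Nq_a$. By Lemma \ref{le-CLN},
$$-\E\,\psi_{V_j}(x_j)=\sum_a\E\int_{A_a}-\psi_{V_{j,a}}\,d\mu\le C\sum_a\big(e^{-\alpha M_a}+M_aq_a\big)\le C\int_X-v\,d\mu .$$
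Finally, $\int v\,(\MA(0)-\mu)\le(n+1)E^*(\mu)$ by the usual comparison of Aubin's functionals \cite[Sections 2 and 5]{BBGZ}, and $\int|v|\,\MA(0)\le C$.
\end{proof}

\begin{lemma}\label{le-convex}
Let $\mu',\mu''$ be probability measures, $0<\epsilon<1$ and $\mu:=(1-\epsilon)\mu'+\epsilon\mu''$. If $E_k(\mu)<\infty$, then $E_k(\mu)\le(1-\epsilon)E_k(\mu')+\epsilon E_k(\mu'')$.
\end{lemma}

\begin{proof}
The numbers $e_j:=\int W_k\,d\big(\mu'^{\otimes(N-j)}\otimes\mu''^{\otimes j}\big)$ are finite, and $E_k(\mu)$ is their binomial average. So it suffices to show that $(e_j)$ is a convex sequence. With $\sigma:=\mu''-\mu'$, this will follow from
\begin{align}\label{ine-posdef}
\iint W_k(x_1,x_2,x_3,\ldots,x_N)\,d\sigma(x_1)\,d\sigma(x_2)\ge0
\end{align}
for almost every $(x_3,\ldots,x_N)$.

Let $s,s'$ be a basis of the sections vanishing at $x_3,\ldots,x_N$. Put $b:=|s|^2+|s'|^2$ and $p:=(s,s')/\sqrt b$, a unit vector of $\mathbb C^2$ defined up to a phase. Up to a constant factor,
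$$|\Delta_k|^2=b(x_1)\,b(x_2)\,\big(1-|\langle p(x_1),p(x_2)\rangle|^2\big).$$
The logarithms of the three factors are bounded above and their sum is integrable, so each is integrable. The first two contribute nothing to (\ref{ine-posdef}), because $\sigma(X)=0$. Minus the third equals $\sum_{r\ge1}r^{-1}|\langle p(x_1),p(x_2)\rangle|^{2r}$, a series of nonnegative positive definite kernels. This proves (\ref{ine-posdef}).
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th-energy}]
By (\ref{ine-liminf}), we may assume that $\mu=\MA(\varphi)$ with $\varphi\in\mathcal E^1\cap\PSH_0$, and we only need an upper bound.

Let $\psi\in\mathcal E^1\cap\PSH_0$, $a\ge1$ and $M\ge0$. We compare $\psi$ with $a\varphi$, as in the mixed energy estimate of \cite[Section 2]{TV}. The comparison principle gives $\mu(\psi+t<a\varphi)\le\MA(\psi/a)(\psi<-t)$. Integrating over $t\ge M$ and expanding $\MA(\psi/a)$, we get
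$$\int_X(a\varphi-\psi-M)_+\,d\mu\le\int_X(-\psi-M)_+\,\MA(\psi/a)\le Ce^{-\alpha M}+Ca^{-1}|I(\psi)| .$$
Hence, for every Borel set $A$,
\begin{align}\label{ine-split}
\int_A-\psi\,d\mu\le\int_A(M-a\varphi)\,d\mu+Ce^{-\alpha M}+Ca^{-1}|I(\psi)| .
\end{align}
Taking $A=X$ gives a constant $C_\mu$, independent of $\psi$, such that
\begin{align}\label{ine-sublinear}
\int_X-\psi\,d\mu\le C_\mu+|I(\psi)|/4 .
\end{align}

Fix $\epsilon\in(0,1/2)$. In (\ref{ine-split}), choose $a$ and $M$ large, and then $A=X\setminus Y$, where $Y=Y_l$ is given by Lemma \ref{le-tame} and $l$ is large. We obtain $q:=\mu(A)<\epsilon$ and
\begin{align}\label{ine-tail}
\int_A-\psi\,d\mu\le\epsilon\big(1+|I(\psi)|/2\big)\quad\text{for all }\psi\in\mathcal E^1\cap\PSH_0 .
\end{align}
Write $\mu=(1-\epsilon)\mu'+\epsilon\mu''$ with $\mu':=\mathbf 1_Y\mu/(1-q)$. Then $0\le\mu''\le\mu+\epsilon^{-1}\mathbf 1_A\mu$, so $E^*(\mu'')\le C_\mu+1$ by (\ref{ine-sublinear}) and (\ref{ine-tail}). Since $\mu'\le(1+3q)\mu$, we also have
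$$I(\psi)-\int\psi\,d\mu'\le(1-q)\Big(I(\psi)-\int\psi\,d\mu\Big)+q\Big(I(\psi)-4\int\psi\,d\mu\Big)\le E^*(\mu)+4\epsilon C_\mu .$$
By Proposition \ref{pro-uniform}, Lemma \ref{le-convex} applies to $\mu$. Using Proposition \ref{pro-tame} for $\mu'$ and Proposition \ref{pro-uniform} for $\mu''$, we conclude that
$$\limsup_{k\to\infty}E_k(\mu)\le E^*(\mu)+4\epsilon C_\mu+C\epsilon(C_\mu+2).$$
It remains to let $\epsilon\to0$.
\end{proof}

\section{Negative temperature setting}\label{sec-Fano}

For Theorem \ref{th-Fano} we must run the replacement argument on subsets of $X^N$ of measure $e^{-N\Lambda}$, with an error $o(1+\Lambda)$ uniformly in $\Lambda$. Compactness of $\PSH_0$ is not enough for this. We will repeatedly use the entropy inequality
\begin{align}\label{ine-entropy}
\int_Xf\,d\nu\le\Ent(\nu)+\log\int_Xe^f\,d\mu_0 .
\end{align}
Together with (F1), it bounds $E^*(\nu)$ and $\sup_{\PSH_0}\int|\psi|\,d\nu$ by $C(1+\Ent(\nu))$.

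The key lemma says that an interpolating section is very unlikely to be close to having a point of high multiplicity. It is similar in spirit to estimates for the least singular value of a rectangular random matrix \cite{RV}.

\begin{lemma}\label{le-singular}
For each $\ell\ge1$ there are $c,C,k_0$ such that for all $k\ge k_0$ and $t\ge0$,
$$\mu_0^{\otimes(N-1)}\Big\{x:\ \log\int_Xe^{-\ell G_k(x,\cdot)}d\mu_0>t\Big\}\le e^{N(C-ct)} .$$
\end{lemma}

\begin{proof}
Fix finitely many coordinate balls of radius $3$ whose concentric unit balls cover $X$. For small $r$, cover these unit balls by $O(r^{-2n})$ Euclidean balls $U=\mathbb B(p,r)$ centered in them. We write $\avg_U$ for the Euclidean mean over $U$.

\emph{Step 1. There is $\eta>0$ such that, for $r$ small, if $\psi\in\PSH_0$ satisfies $\sup_U\psi\ge\eta\log r$ for all $U$, then $\int e^{-\ell\psi}d\mu_0\le C_1/r$.}

For a fixed constant $A$, the function $v:=\psi+A|z-p|^2$ is psh and at most $A$ on $\mathbb B(p,1)$. Its supremum $m(\rho)$ over $\mathbb B(p,\rho)$ is convex in $\log\rho$. Hence, for $r$ small in terms of $\eta$,
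$$m(3r)-m(r)\le\frac{\log3}{|\log r|}\big(A+\eta|\log r|\big)\le2\eta .$$
So $w(z):=(v(p+rz)-m(3r))/(2\eta)$ is psh and nonpositive on $\mathbb B(0,3)$, with $\sup_{\mathbb B(0,1)}w\ge-1$. By the uniform Skoda theorem \cite{GZbook}, $\int_{\mathbb B(0,1)}e^{-\alpha_nw}\le C$ for some $\alpha_n\in(0,1)$ depending only on $n$. With $\eta:=\alpha_n/(2\ell)$, we get $\int_Ue^{-\ell\psi}d\mu_0\le Cr^{2n-1}$. Now sum over $U$.

\emph{Step 2. For each $U$ there is a subspace of $R_k$ of dimension $d\ge cN$ on which $\avg_U|s|^2\ge C^{-k}r^{\eta k/2}H_0(s)$.}

By (F1) and Jensen's inequality, $\avg_U\psi\ge C_2\log r$ for all $\psi\in\PSH_0$, with $C_2\ge1$. Let $k':=\lfloor\eta k/(2C_2)\rfloor$. The Bergman asymptotics provide $s_0\in R_{k-k'}$ with $\psi_{s_0}(p)\ge-1$. Then $\avg_U\psi_{s_0}\ge-C$ by the submean inequality. For nonzero $g\in R_{k'}$, Jensen's inequality gives
$$\log\avg_U|s_0g|^2\ge\log H_0(s_0g)-Ck+C_2k'\log r .$$
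So the subspace $s_0R_{k'}$ has the required property.

\emph{Step 3.} By enlarging $C$, we may assume that $t$ is large. Put $r:=C_1e^{-t}$ and $\tau:=r^{\eta k}$. By Step 1, if $x$ lies in the set to be estimated, then for some $U$ the section $s=\Delta_k(x,\cdot)\ne0$ satisfies
\begin{align}\label{ine-event}
\sup_U|s|^2\le\tau\sup_X|s|^2 .
\end{align}
Fix $U$, and consider the Hermitian forms
$$Q_j(g):=\tau H_0(g)+\avg_U|g|^2+\sum_{i\le j}|g(x_i)|^2,\qquad0\le j\le N-1 .$$
We have $\det Q_{N-1}\le C^{kN}$, and $\det Q_0\ge C^{-kN}\tau^{N-d/2}$ by Step 2.

Let $g_j$ be an $H_0$-unit eigenvector for the least eigenvalue of $Q_{j-1}$, chosen measurably in $x_1,\ldots,x_{j-1}$. Since $s$ vanishes at every $x_i$, (\ref{ine-event}) implies $Q_{j-1}(g_j)\le Q_{j-1}(s)/H_0(s)\le C^k\tau$. Therefore
$$\frac{\det Q_j}{\det Q_{j-1}}=1+B_{Q_{j-1}}(x_j)\ge C^{-k}\tau^{-1}e^{k\psi_{g_j}(x_j)} .$$
Multiplying these $N-1$ inequalities, we see that (\ref{ine-event}) forces
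$$\sum_j\psi_{g_j}(x_j)\le CN+(d/2-1)\,\eta\log r .$$
On the other hand, applying (F1) successively in $x_{N-1},\ldots,x_1$ gives
$$\int e^{-\alpha\sum_j\psi_{g_j}(x_j)}\,d\mu_0^{\otimes(N-1)}\le C^N .$$
So (\ref{ine-event}) has probability at most $C^Nr^{\alpha\eta(d/2-1)}$. Summing over the $O(r^{-2n})$ balls proves the lemma.
\end{proof}

Next we approximate $\theta$-psh functions by a finite-dimensional family, following Demailly \cite{Dem}. By the Ohsawa-Takegoshi theorem (see \cite[Appendix]{GZ05}), there are $\ell_0$ and $C$ with the following property. For all integers $\ell\ge1$, all $\psi\in\PSH_0$ and all $p$ with $\psi(p)>-\infty$, some nonzero $s\in R_{\ell+\ell_0}$ satisfies
\begin{align}\label{ine-OT}
\int_X|s|^2e^{-\ell\psi}dV\le C|s(p)|^2e^{-\ell\psi(p)} .
\end{align}
Let $\mathcal V$ be the finite-dimensional real vector space spanned by the functions $|s|^2$ with $s\in R_{\ell+\ell_0}$. For $M\ge1$ and a signed measure $\sigma$, put
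$$\mathcal G_M:=\big\{\max\{\ell^{-1}\log h,-M\}:\ h\in\mathcal V,\ 0\le h\le1\big\},\qquad\|\sigma\|_M:=\sup_{g\in\mathcal G_M}\Big|\int_Xg\,d\sigma\Big| .$$
The elements of $\mathcal G_M$ take values in $[-M,0]$ and are $C_\ell e^{\ell M}$-Lipschitz.

\begin{lemma}\label{le-approx}
$(i)$ For each $\psi\in\PSH_0$ there is $g\in\mathcal G_M$ such that
$$\int_Xe^{\ell|\psi-g|}d\mu_0\le C\ell^n+e^{-\ell M}\int_Xe^{-\ell\psi}d\mu_0,$$
where $C$ is independent of $\ell,M,\psi$.

$(ii)$ There are positive numbers $\eta_m\to0$, depending on $\ell$ but not on $M$, such that $\int\|\delta_z-\nu\|_M\,d\nu^{\otimes m}(z)\le\eta_mM$ for every probability measure $\nu$.
\end{lemma}

\begin{proof}
Let $b$ be the Bergman function of the form $\int|s|^2e^{-\ell\psi}dV$ on the subspace of $R_{\ell+\ell_0}$ where it is finite. This form dominates $H_0$, so $b\le C_3\ell^n$. We also have $\int be^{-\ell\psi}dV\le N_{\ell+\ell_0}$, and $b\ge e^{\ell\psi}/C$ by (\ref{ine-OT}). Take $h:=b/(C_3\ell^n)$ and the corresponding $g$. Then $(i)$ follows from the pointwise bound
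$$e^{\ell|\psi-g|}\le he^{-\ell\psi}+h^{-1}e^{\ell\psi}+e^{-\ell\psi-\ell M}.$$

The sets $\{h>a\}$ with $h\in\mathcal V$ and $a\in\mathbb R$ form a class of Vapnik-Chervonenkis dimension at most $\dim\mathcal V+1$. So the expected supremum of $|\delta_z(A)-\nu(A)|$ over this class tends to $0$ as $m\to\infty$, uniformly in $\nu$ \cite[Chapter 13]{BLM}. Since $g+M=\int_{-M}^0\mathbf 1_{\{g>t\}}dt$, we get $(ii)$.
\end{proof}

Given $\ell,M,m$ and a probability measure $\nu$ on $X$, we put, for a symmetric probability measure $\bP$ on $X^N$,
$$\disc(\bP):=\int\|\delta_{(x_1,\ldots,x_m)}-\nu\|_M\,d\bP(x).$$

\begin{lemma}\label{le-exchange}
For every $\epsilon>0$ there are $\ell$, $\kappa\ge1$ and $k_0$ with the following property. Let $k\ge k_0$, $\Lambda\ge1$ and $M:=\kappa\Lambda$. Let $\bP,\bP'\le e^{N\Lambda}\mu_0^{\otimes N}$ be symmetric probability measures. Then for all $\nu$ and all $m\le N$,
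$$\Big|\int W_k\,d\bP-\int W_k\,d\bP'\Big|\le\epsilon\Lambda+\disc(\bP)+\disc(\bP')+2mM/N .$$
\end{lemma}

\begin{proof}
We use (\ref{eq-exchange}) with $x,y$ independent, of laws $\bP,\bP'$. Let $\nu_j$ be the conditional law of $x_j$ given $(x_i)_{i<j}$, and $\nu_j'$ that of $y_j$ given $(y_i)_{i>j}$. By the chain rule for entropy, $\sum_j\E\,\Ent(\nu_j)$ and $\sum_j\E\,\Ent(\nu'_j)$ are at most $N\Lambda$.

The law of the $N-1$ points defining $\psi_j$ is at most $e^{2N\Lambda}\mu_0^{\otimes(N-1)}$. By Lemma \ref{le-singular}, $\xi_j:=\log\int e^{-\ell\psi_j}d\mu_0$ exceeds $t$ with probability at most $e^{N(2\Lambda+C-ct)}$. Hence $\E(\xi_j-\ell M)_+\le1$ if $\kappa$ and $k_0$ are large in terms of $\ell$.

Let $g_j\in\mathcal G_M$ approximate $\psi_j$ as in Lemma \ref{le-approx}$(i)$, up to a factor $2$. Using a countable dense subset of $\mathcal G_M$, we choose it as a measurable function of $\psi_j$. Then $\E\log\int e^{\ell|\psi_j-g_j|}d\mu_0\le\log(C\ell^n)$, with $C$ independent of $\ell$. Applying (\ref{ine-entropy}) to $\nu_j$ and $\nu_j'$ gives
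$$\frac1N\sum_j\E\big(|\psi_j-g_j|(x_j)+|\psi_j-g_j|(y_j)\big)\le\frac2\ell\big(\Lambda+\log(C\ell^n)\big).$$
We fix $\ell$ so that the right-hand side is at most $\epsilon\Lambda$ for all $\Lambda\ge1$.

It remains to estimate $|\E(g_j(x_j)-g_j(y_j))|$. It is always at most $M$, and also at most $\E\|\nu_j-\nu\|_M+\E\|\nu'_j-\nu\|_M$. If $j\le N-m+1$, then by symmetry $\nu_j$ is a conditional expectation of $\delta_{(x_j,\ldots,x_{j+m-1})}$, so $\E\|\nu_j-\nu\|_M\le\disc(\bP)$. In the same way, $\E\|\nu_j'-\nu\|_M\le\disc(\bP')$ if $j\ge m$. Summing over $j$ gives the result.
\end{proof}

\begin{proposition}\label{pro-sets}
For every $\epsilon>0$ there is $k_0$ with the following property. Let $k\ge k_0$, and let $A\subset X^N$ be a symmetric Borel set with $\mu_0^{\otimes N}(A)=e^{-N\Lambda}>0$. Then there is $\nu$ in the closed convex hull of $\{\delta_x:x\in A\}$ such that
$$\Ent(\nu)\le\Lambda+\epsilon(1+\Lambda),\qquad\inf_AW_k\le E^*(\nu)+\epsilon(1+\Lambda).$$
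\end{proposition}

\begin{proof}
We may assume $\epsilon<1$, and it suffices to get the second bound with $C\epsilon$ in place of $\epsilon$, where $C$ is independent of $\epsilon$. Put $\Lambda_1:=1+\Lambda$ and $\Lambda_2:=14\Lambda_1/\epsilon$. Let $\ell,\kappa$ be given by Lemma \ref{le-exchange} for $\epsilon^2$, and let $M:=\kappa\Lambda_2$. Choose $m$ with $\eta_mM\le\epsilon^2\Lambda_1$. The numbers $\ell,\kappa,m$ depend only on $\epsilon$, and so will every lower bound imposed on $k$.

\emph{Step 1: choice of $\nu$.} By Lemma \ref{le-approx}$(ii)$, every probability measure is within $\eta_mM$ of some $\delta_z$ with $z\in X^m$, for the seminorm $\|\cdot\|_M$. Move the points of $z$ to a fixed net of mesh $\eta_me^{-\ell M}/C_\ell$. We see that the set of probability measures is covered by at most $e^{C_\epsilon M}$ closed balls of radius $2\eta_mM$.

For large $k$ we have $C_\epsilon M\le N\epsilon\Lambda_1$. So there is a symmetric set $A'\subset A$ of measure at least $e^{-N(\Lambda+\epsilon\Lambda_1)}$ whose empirical measures lie in one of these balls. Let $\bP$ be the normalized restriction of $\mu_0^{\otimes N}$ to $A'$, and let $\nu:=\int\delta_x\,d\bP$ be its one-point marginal. By superadditivity of entropy,
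$$\Ent(\nu)\le\Lambda+\epsilon\Lambda_1\le2\Lambda_1 .$$
On $A'$ we have $\|\delta_x-\nu\|_M\le4\eta_mM$. By symmetry, $(x_1,\ldots,x_m)$ is a sample without replacement from $x$. For $N\ge m^2$, the law of such a sample is at most $2\delta_x^{\otimes m}$. Hence $\disc(\bP)\le6\eta_mM$.

\emph{Step 2: a comparison process.} The measure $\nu$ has bounded density, so Lemma \ref{le-DPP} applies. Let $H$ maximize $J_\nu$, with eigenvalues $e^{k\lambda_i}$ and $\min\lambda_i=0$. Put $\bar\lambda:=N^{-1}\sum\lambda_i$ and $\phi:=k^{-1}\log B_H$. Then $\phi\ge\psi_s$ for some $s$, and
$$-\bar\lambda-\int\phi\,d\nu=J_\nu(H)\ge J_\nu(H_0)\ge-1 .$$
Thus $\bar\lambda\le C\Lambda_1$ by (\ref{ine-entropy}). The cocycle property of the energy and Lemma \ref{le-geodesic} give
$$I(\phi)=I_k(\phi-k^{-1}\log B)+I(k^{-1}\log B)\ge-(1+\epsilon_k)\bar\lambda .$$
So $J_\nu(H)\le E^*(\nu)+\epsilon_k\bar\lambda$. For large $k$ it follows that
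$$\int W_k\,d\bP_\nu\le E^*(\nu)+\epsilon\Lambda_1 .$$
Moreover $W_k\ge-\epsilon$ by (\ref{ine-Hadamard}), and $E^*(\nu)\le C\Lambda_1$. By Markov's inequality for $W_k+\epsilon$, the event
$$W_k\le E^*(\nu)+C\epsilon\Lambda_1$$
has $\bP_\nu$-probability at least $\epsilon/2$. Let $f:=d\nu/d\mu_0$. Since $\int\log_+f\,d\nu\le3\Lambda_1$, the event
$$\sum_j\log_+f(x_j)\le12N\Lambda_1/\epsilon$$
has $\bP_\nu$-probability at least $1-\epsilon/4$.

Let $\bP'$ be $\bP_\nu$ conditioned on both events. It is symmetric and at most $4\bP_\nu/\epsilon$. By Lemma \ref{le-DPP}$(i)$, for large $k$ we have $\bP'\le e^{N\Lambda_2}\mu_0^{\otimes N}$, and the $m$-point marginal of $\bP_\nu$ is at most $2\nu^{\otimes m}$. Hence $\disc(\bP')\le8\eta_mM/\epsilon\le8\epsilon\Lambda_1$. Lemma \ref{le-exchange} now gives
$$\inf_AW_k\le\int W_k\,d\bP\le\int W_k\,d\bP'+\epsilon^2\Lambda_2+14\epsilon\Lambda_1+2mM/N\le E^*(\nu)+C\epsilon\Lambda_1$$
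for large $k$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th-Fano}]
For a Borel set $K$ of probability measures, put
$$Z_k(K):=\int_{\{\delta_x\in K\}}e^{\gamma NW_k}\,d\mu_0^{\otimes N}.$$
The first two assertions follow once we show that
\begin{align}\label{ine-LDP}
\liminf_{k\to\infty}\frac{\log Z_k(O)}N\ge-\inf_OF_\gamma,\qquad\limsup_{k\to\infty}\frac{\log Z_k(K)}N\le-\inf_KF_\gamma
\end{align}
for $O$ open and $K$ closed.

Let $\nu\in O$ have finite entropy, and let $\epsilon>0$. By (\ref{ine-Hadamard}) for a suitable $u$, we have $W_k(x)\ge E^*(\nu)-\epsilon$ when $k$ is large and $\delta_x$ lies in a small neighborhood of $\nu$. Sanov's theorem then gives the first inequality.

For the second, fix $\gamma<\gamma'<\delta(L)$, so that $\gamma'E^*\le\Ent+C$. Then the entropy is bounded on each sublevel set of $F_\gamma$. Since $E^*$ is weakly continuous on sets of bounded entropy \cite[Theorem 2.17]{BBEGZ}, the function $F_\gamma$ is lower semi-continuous. By covering $K$ with finitely many small closed convex neighborhoods, we may therefore assume that $K$ is convex.

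Let $S\ge-\inf_KF_\gamma$ be a real number and $\epsilon>0$ small. For large $k$, the sets
$$A_i:=\{x:\ \delta_x\in K,\ i\epsilon\le W_k(x)<(i+1)\epsilon\},\qquad i\ge-1,$$
cover $\{\delta_x\in K\}$ up to a null set. If $A_i$ has measure $e^{-N\Lambda_i}>0$, then Proposition \ref{pro-sets} gives
$$\gamma i\epsilon\le S+\Lambda_i+C\epsilon(1+\Lambda_i),\qquad\gamma'i\epsilon\le C+\Lambda_i+C\epsilon(1+\Lambda_i).$$
The second inequality yields $\gamma i\epsilon-\Lambda_i\le C-ci\epsilon$, with $c,C$ independent of small $\epsilon$. Fix $M>0$ with $C-cM\le S$. When $i\epsilon\le M$, the first inequality yields $\gamma i\epsilon-\Lambda_i\le S+C'\epsilon$, where $C'$ depends on $M$ and $S$ but not on $\epsilon$. Hence
$$Z_k(K)\le e^{\gamma N\epsilon}\Big((M/\epsilon+2)\,e^{N(S+C'\epsilon)}+\sum_{i\epsilon>M}e^{N(C-ci\epsilon)}\Big).$$
Letting $k\to\infty$ and then $\epsilon\to0$ gives $\limsup N^{-1}\log Z_k(K)\le S$. This proves (\ref{ine-LDP}).

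Finally, if $X$ is Fano with a unique K\"ahler-Einstein metric, then $\delta(K_X^{-1})>1$ \cite{BBJ,Zhang}. For the given $\mu_0$, the functional $F_1\circ\MA$ is the Mabuchi K-energy up to a constant, and the only minimizer of $F_1$ is the normalized K\"ahler-Einstein volume form \cite[Theorem 4.8]{BBEGZ}. The large deviation principle implies that $\delta_x$ converges to it in probability.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{ABS} R. Andreasson, R. J. Berman and L. Svensson, \emph{Gibbs polystability of Fano manifolds, stability thresholds and symmetry breaking}, arXiv:2511.16173.
\bibitem{Ber14} R. J. Berman, \emph{Determinantal point processes and fermions on complex manifolds: large deviations and bosonization}, Comm. Math. Phys., 327 (2014).
\bibitem{Ber17} R. J. Berman, \emph{Large deviations for Gibbs measures with singular Hamiltonians and emergence of K\"ahler-Einstein metrics}, Comm. Math. Phys., 354 (2017); arXiv:1609.05422.
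\bibitem{Ber18} R. J. Berman, \emph{K\"ahler-Einstein metrics, canonical random point processes and birational geometry}, Proc. Sympos. Pure Math., 97.1 (2018).
\bibitem{Ber21} R. J. Berman, \emph{K\"ahler-Einstein metrics and Archimedean zeta functions}, arXiv:2112.04791.
\bibitem{BB} R. J. Berman and S. Boucksom, \emph{Growth of balls of holomorphic sections and energy at equilibrium}, Invent. Math., 181 (2010).
\bibitem{BBEGZ} R. J. Berman, S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{K\"ahler-Einstein metrics and the K\"ahler-Ricci flow on log Fano varieties}, J. Reine Angew. Math., 751 (2019).
\bibitem{BBGZ} R. J. Berman, S. Boucksom, V. Guedj and A. Zeriahi, \emph{A variational approach to complex Monge-Amp\`ere equations}, Publ. Math. IH\'ES, 117 (2013).
\bibitem{BBJ} R. J. Berman, S. Boucksom and M. Jonsson, \emph{A variational approach to the Yau-Tian-Donaldson conjecture}, J. Amer. Math. Soc., 34 (2021).
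\bibitem{BBWN} R. J. Berman, S. Boucksom and D. Witt Nystr\"om, \emph{Fekete points and convergence towards equilibrium measures on complex manifolds}, Acta Math., 207 (2011).
\bibitem{BL} T. Bloom and N. Levenberg, \emph{Pluripotential energy}, Potential Anal., 36 (2012).
\bibitem{BLM} S. Boucheron, G. Lugosi and P. Massart, \emph{Concentration inequalities}, Oxford University Press, 2013.
\bibitem{BEGZ} S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{Monge-Amp\`ere equations in big cohomology classes}, Acta Math., 205 (2010).
\bibitem{BLY} J.-P. Bourguignon, P. Li and S.-T. Yau, \emph{Upper bound for the first eigenvalue of algebraic submanifolds}, Comment. Math. Helv., 69 (1994).
\bibitem{Cegrell} U. Cegrell, \emph{Pluricomplex energy}, Acta Math., 180 (1998).
\bibitem{DDL} T. Darvas, E. Di Nezza and C. H. Lu, \emph{Relative pluripotential theory on compact K\"ahler manifolds}, arXiv:2303.11584.
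\bibitem{Dem} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom., 1 (1992).
\bibitem{DT} E. Di Nezza and S. Trapani, \emph{Monge-Amp\`ere measures on contact sets}, Math. Res. Lett., 28 (2021).
\bibitem{Dinew} S. Dinew, \emph{Uniqueness in $\mathcal E(X,\omega)$}, J. Funct. Anal., 256 (2009).
\bibitem{DGZ} S. Dinew, V. Guedj and A. Zeriahi, \emph{Open problems in pluripotential theory}, arXiv:1511.00705.
\bibitem{DN} T.-C. Dinh and V.-A. Nguy\^en, \emph{Characterization of Monge-Amp\`ere measures with H\"older continuous potentials}, J. Funct. Anal., 266 (2014); arXiv:1204.4883.
\bibitem{TV} Do Duc Thai and D.-V. Vu, \emph{Complex Monge-Amp\`ere equations with solutions in finite energy classes}, arXiv preprint, 2020.
\bibitem{Don05} S. K. Donaldson, \emph{Scalar curvature and projective embeddings, II}, Q. J. Math., 56 (2005).
\bibitem{Don09} S. K. Donaldson, \emph{Some numerical results in complex differential geometry}, Pure Appl. Math. Q., 5 (2009).
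\bibitem{FO} K. Fujita and Y. Odaka, \emph{On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J., 70 (2018).
\bibitem{GZ05} V. Guedj and A. Zeriahi, \emph{Intrinsic capacities on compact K\"ahler manifolds}, J. Geom. Anal., 15 (2005).
\bibitem{GZ07} V. Guedj and A. Zeriahi, \emph{The weighted Monge-Amp\`ere energy of quasiplurisubharmonic functions}, J. Funct. Anal., 250 (2007).
\bibitem{GZbook} V. Guedj and A. Zeriahi, \emph{Degenerate complex Monge-Amp\`ere equations}, EMS Tracts in Mathematics 26, 2017.
\bibitem{HKPV} J. B. Hough, M. Krishnapur, Y. Peres and B. Vir\'ag, \emph{Determinantal processes and independence}, Probab. Surv., 3 (2006).
\bibitem{Kol} S. Ko{\l}odziej, \emph{The complex Monge-Amp\`ere equation}, Acta Math., 180 (1998).
\bibitem{RV} M. Rudelson and R. Vershynin, \emph{Smallest singular value of a random rectangular matrix}, Comm. Pure Appl. Math., 62 (2009).
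\bibitem{SZ} B. Shiffman and S. Zelditch, \emph{Distribution of zeros of random and quantum chaotic sections of positive line bundles}, Comm. Math. Phys., 200 (1999).
\bibitem{Yau} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I}, Comm. Pure Appl. Math., 31 (1978).
\bibitem{Zel} S. Zelditch, \emph{Szeg\H{o} kernels and a theorem of Tian}, Int. Math. Res. Not., 1998, no. 6.
\bibitem{Zhang} K. Zhang, \emph{A quantization proof of the uniform Yau-Tian-Donaldson conjecture}, J. Eur. Math. Soc., 26 (2024).
\end{thebibliography}

\end{document}
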